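\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\seq{\subseteq}
\def\smd{\mathbin{\triangle}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\FOP{\operatorname{FOP}}
\def\NFOP{\operatorname{NFOP}}
\def\VC{\operatorname{VC}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}
\newcommand{\claim}{\hfill$\dashv$}

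\title[Stable regularity and domination in every arity]{Stable regularity and generic compact domination in every arity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The functional order property $\FOP_k$ is a $(k+1)$-ary analogue of the order property. We prove structure and regularity theorems, for every $k$, for finite relations and for subsets of arbitrary finite groups that omit $\FOP_k$. For relations, the irregular part can be confined to cells of lower arity and small exceptional classes, and this property characterizes the omission of $\FOP_k$. For a subset $A$ of a pseudofinite group, the translates of $A$ generate a finite extension of the factor of order $k-1$. The finite group governing this extension is abelian as soon as $k\geq 2$. We also prove generic compact domination for relations, and for subsets of abelian groups, of bounded $\VC_k$-dimension. In finite abelian groups, these results describe $A$ by nil-Bohr neighborhoods, outside an exceptional set, with an error that decays arbitrarily fast in the complexity of the description.
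\end{abstract}

\maketitle

\section{Introduction and statement of results}

Szemer\'{e}di's regularity lemma \cite{Szem} and Green's arithmetic regularity lemma \cite{Green} cut a large finite object into boundedly many pieces, on most of which it behaves randomly. In general the pieces have intermediate densities, and a few of them are irregular. Model theory accounts for both features. Bounded VC-dimension forces the densities to be close to $0$ or $1$ \cite{AFN,LS}, and stability allows one to dispense with irregular pairs \cite{MS}. Arithmetic versions were found by Terry and Wolf \cite{TW1} and by Alon, Fox, and Zhao \cite{AFZ} in abelian groups of bounded exponent. For arbitrary finite groups, Conant, Pillay, and Terry proved the following.

\begin{theorem}[\cite{CPT1,CPT2}]\label{thm:CPT}
For any $\ell\geq 1$ and $\epsilon>0$ there is $n$ such that the following hold for every finite group $G$ and every $A\seq G$.
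\begin{enumerate}[$(a)$]
\item If the relation $xy\in A$ omits the half-graph of height $\ell$, then there are a normal subgroup $H$ of index at most $n$, and a union $D$ of cosets of $H$, with $|A\smd D|<\epsilon|H|$.
\item If this relation has VC-dimension less than $\ell$, then there are a Bohr neighborhood $B$, of rank at most $n$ and width at least $1/n$ in a normal subgroup of index at most $n$, a union $D$ of at most $n$ translates of $B$, and a set $Z$ with $|Z|<\epsilon|G|$, such that $|(A\smd D)\setminus Z|<\epsilon|B|$.
\end{enumerate}
\end{theorem}

In both parts the error is small compared to a single piece of the decomposition. This reflects two exact statements about pseudofinite groups. A stable set factors through a \emph{finite} quotient, up to measure zero. A set of finite VC-dimension factors through a compact quotient in which its \emph{boundary is null}, a property known as generic compact domination.

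The aim of this article is to find what these two statements become in higher arity. A \textbf{pattern} is a relation $R\seq I_0\times\dots\times I_k$ between nonempty finite sets. A relation $E\seq V_0\times\dots\times V_k$ \textbf{contains} $R$ if there are maps $I_j\to V_j$ under which $E$ pulls back to $R$; otherwise $E$ \textbf{omits} $R$. Omitting some pattern is equivalent to having finite $\VC_k$-dimension. The role of the half-graph is played by the pattern
\[
\FOP_k(\ell)=\big\{(f,i_1,\dots,i_k)\in[\ell]^{[\ell]^{k-1}}\times[\ell]^k:\ i_k\leq f(i_1,\dots,i_{k-1})\big\},
\]
where $[\ell]=\{1,\dots,\ell\}$. We call $E$ \textbf{$\ell$-$\NFOP_k$} if it omits this pattern. For a subset $A$ of a group $G$, these terms refer to the relation
\[
\Gamma_k(A)=\{(x_0,\dots,x_k)\in G^{k+1}:x_0x_1\cdots x_k\in A\}.
\]

Terry and Wolf introduced $\FOP_2$. They proved regularity lemmas with ``linear error'' for $\NFOP_2$ subsets of $\F_p^N$ with $p$ odd \cite{TW2}, and for $\NFOP_2$ $3$-uniform hypergraphs \cite{TW3}. Abd Aldaim, Conant, and Terry \cite{ACT} developed the model theory of $\NFOP_k$ for all $k$. As far as we know, no corresponding regularity lemma was available for $k\geq 3$, or for $k=2$ in other groups. Under bounded $\VC_k$-dimension, approximation up to a \emph{fixed} error is due to Chernikov and Towsner \cite{CT1} for relations, and to Terry and Wolf \cite{TW4} for $k=2$ in $\F_p^N$. These results do not give an error that is small compared to a piece.

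We begin with relations. Let $V=V_0\times\dots\times V_k$. A \textbf{$j$-ary partition with $m$ classes} consists of a partition of $\prod_{i\in S}V_i$ into at most $m$ classes, for each set $S$ of $j$ coordinates. A \textbf{cell} is a subset of $V$ obtained by prescribing one class for each $S$. An \textbf{error function} is any map $\delta\colon\Z^+\to(0,1]$.

\begin{theorem}\label{thm:rel}
Fix $k,\ell\geq 1$, a pattern $R$, some $\epsilon>0$, and an error function $\delta$. There is $n$ such that the following hold for every finite relation $E\seq V$.
\begin{enumerate}[$(a)$]
\item If $E$ omits $R$, then there are a $k$-ary partition with $m\leq n$ classes, and unions of cells $D$ and $Z$, such that $|Z|<\epsilon|V|$ and $|(E\smd D)\setminus Z|<\delta(m)|V|$.
\item If $E$ is $\ell$-$\NFOP_k$ in every ordering of its coordinates, then there are
\begin{enumerate}[\hspace{5pt}$\ast$]
\item a $k$-ary partition with $q$ classes and a $(k-1)$-ary partition with $m$ classes, where $q\leq m\leq n$,
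\item sets $J_0,\dots,J_k\seq V$ with $|J_j|<\epsilon|V|$, where membership in $J_j$ does not depend on the $j$th coordinate,
\item a union $Z$ of cells of the $(k-1)$-ary partition, with $|Z|<\delta(q)|V|$, and
\item a union $D$ of cells of the common refinement of the two partitions,
\end{enumerate}
such that $|(E\smd D)\setminus(Z\cup J_0\cup\dots\cup J_k)|<\delta(m)|V|$.
\end{enumerate}
\end{theorem}

For $k=1$, the set $Z$ in $(b)$ is empty, and we recover stable graph regularity in the strong form of \cite{MP,CT2}. Each conclusion characterizes its hypothesis (Proposition \ref{prop:converse}).

We turn to arbitrary finite groups. Say that a function $\beta$ on a finite group $G$ has \textbf{order $j$, with complexity $n$ and error $\eta$}, if there is a $j$-ary partition of $G^{j+1}$ with $n$ classes, and a function constant on its cells, which agrees with $\beta(x_0\cdots x_j)$ outside a set of density less than $\eta$. Functions of order $0$ are nearly constant. Functions of order $1$ are essentially those described by the Bohr neighborhoods of Theorem \ref{thm:CPT}$(b)$. The next result says that an $\NFOP_k$ set is an ordinary stable set in a finite abelian group, pulled back along a polynomial-like map, and varying with data of lower order.

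\begin{theorem}\label{thm:group}
For any $k\geq 2$, $\ell\geq 1$, and error function $\delta$, there is $n$ such that the following holds. Suppose $G$ is a finite group and $A\seq G$ is $\ell$-$\NFOP_k$. Then there are
\begin{enumerate}[\hspace{5pt}$\ast$]
\item an \emph{abelian} group $K$ of order $q\leq n$,
\item a map $P\colon G\to K$, and
\item a map $U$ assigning a subset $U(x)\seq K$ to each $x\in G$,
\end{enumerate}
satisfying the following properties.
\begin{enumerate}[$(i)$]
\item \textnormal{(order)} The map $U$, and the derivative $x\mapsto P(xh)-P(x)$ for every $h\in G$, have order $k-1$, with complexity $n$ and error $\delta(q)$.
\item \textnormal{(structure)} $|A\smd\{x:P(x)\in U(x)\}|<\delta(q)|G|$.
\item \textnormal{(regularity)} Every nonempty level set $B$ of $U$ has size at least $|G|/n$. For every $a\in K$, the set $B\cap P^{-1}(a)$ has size $(1\pm\delta(q))|B|/q$, and the density of $A$ in it is less than $\delta(q)$ or greater than $1-\delta(q)$.
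\item \textnormal{(stability)} There are no $a_1,\dots,a_\ell\in K$ and translates $U_1,\dots,U_\ell$ of values of $U$ such that $a_s\in U_t$ if and only if $t\leq s$.
\end{enumerate}
\end{theorem}

For $k=1$, the corresponding map $P$ is a homomorphism, and $K$ can be any finite group. Thus commutativity of $K$ is special to higher arity.

In abelian groups we can make the algebraic structure exact, and extend both parts of Theorem \ref{thm:CPT}. We use compact nilspaces of finite rank, which generalize both nilmanifolds and finite abelian groups (see Section \ref{sec:abelian}). There are countably many of these. We fix an enumeration, call the index of a nilspace its \textbf{complexity}, and fix a compatible metric $d$ on each.

\begin{theorem}\label{thm:abelian}
For any $k\geq 1$, pattern $R$, $\epsilon>0$, and error function $\delta$, there is $n$ such that the following holds. Suppose $G$ is a finite abelian group, $A\seq G$, and $\Gamma_k(A)$ omits $R$. Then there are
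\begin{enumerate}[\hspace{5pt}$\ast$]
\item an integer $m\leq n$ and a $k$-step nilspace $X$ of complexity at most $m$,
\item a morphism $\phi\colon G\to X$ whose nil-Bohr neighborhoods $B_g=\{x\in G:d(\phi(x),\phi(g))<1/m\}$ all have size at least $|G|/n$, and
\item a set $Z\seq G$ with $|Z|<\epsilon|G|$,
\end{enumerate}
satisfying the following properties.
\begin{enumerate}[$(i)$]
\item \textnormal{(structure)} There is a union $D$ of at most $n$ of the sets $B_g$ such that
\[
|(A\smd D)\setminus Z|<\delta(m)|G|.
\]
\item \textnormal{(regularity)} For $g\notin Z$, either $|B_g\cap A|<\delta(m)|B_g|$ or $|B_g\setminus A|<\delta(m)|B_g|$.
\end{enumerate}
Moreover, if $R=\FOP_k(\ell)$, then the last structure group of $X$ is finite, and $Z$ is pulled back from the $(k-1)$-step factor of $X$.
\end{theorem}

By a \textbf{polynomial of degree at most $j$} on $\F_p^N$ we mean a map to $\R/\Z$ whose $(j+1)$-fold additive derivatives vanish.

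\begin{corollary}\label{cor:concrete}
Fix $k,\ell\geq 1$, $\epsilon>0$, and an error function $\delta$.
\begin{enumerate}[$(a)$]
\item For each prime $p$ there is $n$ with the following property. If $A\seq\F_p^N$ is $\ell$-$\NFOP_k$, then for some $m\leq n$ there are a set $D$ determined by $m$ polynomials of degree at most $k$, and a set $Z$ determined by $m$ polynomials of degree at most $k-1$, such that $|Z|<\epsilon p^N$ and $|(A\smd D)\setminus Z|<\delta(m)p^N$.
\item For $\ell$-$\NFOP_k$ subsets of $\Z/p\Z$, with $p$ a sufficiently large prime, Theorem \ref{thm:abelian} holds with a $(k-1)$-step nilspace $X$.
\end{enumerate}
\end{corollary}

Part $(b)$ extends the fact that stable subsets of $\Z/p\Z$ have density near $0$ or $1$. In cyclic groups of prime order, $\NFOP_k$ forces the same structure as bounded $\VC_{k-1}$-dimension.

As in \cite{CPT2}, each theorem is deduced from a companion statement about ultraproducts, and so we obtain no explicit bounds. The starting point is that $\NFOP_k$ implies ordinary stability \emph{relative to} the $\sigma$-algebra of lower arity information. A tree argument then shows that the relevant extension of $\sigma$-algebras is atomic (Section \ref{sec:relative}). Domination is proved by changing the colors in a configuration one at a time (Section \ref{sec:rel}). This adapts an idea of Simon \cite{Simon}; see also \cite{Pillay} for graphs and \cite{QY} for a related result in topological dynamics. In a group, invariance makes the atomic extension finite, and a comparison of left and right translations makes it abelian (Section \ref{sec:group}). Only Section \ref{sec:abelian} uses higher order Fourier analysis, in the form of the structure theory of Candela and Szegedy \cite{CS1,CS2}.

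\section{Preliminaries}

\subsection{Loeb measure and cylinders}
Fix a nonprincipal ultrafilter on $\N$. A \textbf{pseudofinite} set or group is an ultraproduct of nonempty finite ones, and $\mu$ denotes the Loeb measure on it. Every measurable set agrees almost everywhere with an internal set, and Fubini's theorem holds for finite products (see, e.g., \cite{ES}). All $\sigma$-algebras contain the null sets, and relations between measurable sets or functions are understood almost everywhere (a.e.).

The \textbf{support} of a set $B$ over a $\sigma$-algebra $\cB$ is $\supp(B)=\{\E(1_B|\cB)>0\}$. It is the smallest set in $\cB$ containing $B$, and it commutes with countable unions. Finitely many sets are \textbf{compatible over $\cB$} if the intersection of their supports has positive measure.

Let $(V_i)_{i\in I}$ be a finite family of pseudofinite sets, and write $V_S=\prod_{i\in S}V_i$. Let $\cL_S$ be the $\sigma$-algebra of measurable sets depending only on the coordinates in $S$. A \textbf{down-set} is a nonempty family $\cD$ of subsets of $I$ closed under taking subsets, and we put $\cL_\cD=\bigvee_{S\in\cD}\cL_S$. For $S\neq\emptyset$, let $\cL_S^-=\bigvee_{T\subsetneq S}\cL_T$. This $\sigma$-algebra is generated by the \textbf{cylinder intersections} in $V_S$, which are the sets $\bigcap_{i\in S}C_i$ with $C_i\in\cL_{S\setminus\{i\}}$. The next two lemmas are standard, and we include the short proofs.

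\begin{lemma}\label{lem:loeb}
Let $f$ be bounded and measurable on $V_I$.
\begin{enumerate}[$(a)$]
\item If $f$ is $\cL_S$-measurable and $S\notin\cD$, then $f-\E(f|\cL_S^-)$ is orthogonal to $L^2(\cL_\cD)$.
\item If $f$ is $\cL_\cD$-measurable, then $\E(f|\cL_{\cD'})=\E(f|\cL_{\cD\cap\cD'})$.
\item Let $\cD=\{T:T\not\supseteq S\}$. For almost every $y\in V_{I\setminus S}$, we have $\E(f|\cL_\cD)(\cdot,y)=\E(f(\cdot,y)|\cL_S^-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$. The space $L^2(\cL_\cD)$ is spanned by products of bounded $\cL_T$-measurable functions, for $T\in\cD$. Once the coordinates outside $S$ are fixed, such a product is $\cL_S^-$-measurable. Now apply Fubini's theorem.

Part $(b)$. We show that $\E(f|\cL_{\cD'})$ is $\cL_{\cD\cap\cD'}$-measurable, by induction on $|\cD\setminus\cD'|$. Let $S$ be maximal in $\cD\setminus\cD'$, so that $\cD''=(\cD\cup\cD')\setminus\{S\}$ is a down-set. We may assume $f=ab$, where $a$ is $\cL_{\cD\setminus\{S\}}$-measurable and $b$ is $\cL_S$-measurable. By $(a)$, $\E(f|\cL_{\cD''})=a\,\E(b|\cL_S^-)$. The induction hypothesis applies to this function.

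Part $(c)$. Almost all sections of an $\cL_\cD$-measurable function are $\cL_S^-$-measurable. So it suffices to show that if $g$ is bounded and orthogonal to $L^2(\cL_\cD)$, then almost all of its sections are orthogonal to $L^2(\cL_S^-)$. Represent $g$ by an internal function. For each $y$, choose internally a cylinder intersection $C_y\seq V_S$ maximizing $|\int_{C_y}g(\cdot,y)|$. The function $1_{C_y}(x)$ is $\cL_\cD$-measurable, and remains so after multiplication by a function of $y$. Hence the maximum vanishes for almost every $y$.
\end{proof}

Given finite nonempty sets $(I_i)_{i\in S}$, a \textbf{configuration} is a choice of points $x^i_a\in V_i$ for $i\in S$ and $a\in I_i$. For $\alpha\in\prod_iI_i$, write $x_\alpha=(x^i_{\alpha_i})_{i\in S}\in V_S$. Applying Jensen's inequality in each coordinate gives
\begin{equation}\label{eq:jensen}
\int\prod_\alpha g(x_\alpha)\geq\Big(\int g\Big)^{\prod_i|I_i|}\qquad\text{for bounded measurable } g\geq 0.
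\end{equation}

\begin{lemma}\label{lem:count}
Suppose $B_1,\dots,B_\ell\seq V_S$ are compatible over $\cL_S^-$. For any map $r\colon\prod_iI_i\to[\ell]$, there is a configuration with $x_\alpha\in B_{r(\alpha)}$ for all $\alpha$.
\end{lemma}
\begin{proof}
In $\int\prod_\alpha 1_{B_{r(\alpha)}}(x_\alpha)$, Lemma \ref{lem:loeb}$(a)$ lets us replace the factors, one at a time, by their conditional expectations over $\cL_S^-$. Now apply \eqref{eq:jensen} to the nonzero function $g=\min_s\E(1_{B_s}|\cL_S^-)$.
\end{proof}

\subsection{Factors of a pseudofinite group}
Let $G$ be a pseudofinite group. We repeatedly use two simple facts. A measurable function that is invariant under all right translations is constant, by Fubini's theorem. A subgroup containing almost every element of $G$ is equal to $G$.

For $j\geq 0$, let $\Pi\colon G^{j+1}\to G$ be the product map, and write $\cL^-$ for $\cL^-_{\{0,\dots,j\}}$. The \textbf{factor of order $j$} is the $\sigma$-algebra $\cZ_j$ of measurable sets $B\seq G$ with $\Pi^{-1}(B)\in\cL^-$. It is invariant under left and right translations, and $\cZ_0$ is trivial.

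\begin{lemma}\label{lem:factor}
If $f$ is bounded and measurable on $G$, then $\E(f\circ\Pi|\cL^-)=\E(f|\cZ_j)\circ\Pi$. If $F$ is bounded and measurable on $G^2$, then there is a measurable $F'$ on $G^2$ with $F'(\cdot,h)=\E(F(\cdot,h)|\cZ_j)$ for almost every $h$.
\end{lemma}
\begin{proof}
Consider the maps $(x_i)_i\mapsto(a_i^{-1}x_ia_{i+1})_i$, where $a_0=a_{j+1}=1$. They preserve $\mu$, $\cL^-$, and $\Pi$, and they act simply transitively on each fibre of $\Pi$. Averaging over them shows that $\E(f\circ\Pi|\cL^-)=f'\circ\Pi$ for some $f'$. Then $f'$ is $\cZ_j$-measurable and $f-f'$ is orthogonal to $L^2(\cZ_j)$. For the second statement, apply Lemma \ref{lem:loeb}$(c)$ to $F(\Pi(x),h)$ and average over the fibres of $\Pi$.
\end{proof}

\section{Stability over a $\sigma$-algebra}\label{sec:relative}

Let $(\Omega,\cA,\mu)$ be a probability space, $\cB\seq\cA$ a $\sigma$-algebra, and $\cF\seq\cA$ a family of sets.

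\begin{definition}
The family $\cF$ is \textbf{$\ell$-stable over $\cB$} if there are no $F_1,\dots,F_\ell\in\cF$ for which the sets
\begin{equation}\label{eq:stairs}
B_s=\bigcap_{t\leq s}F_t\setminus\bigcup_{t>s}F_t\qquad(s\in[\ell])
\end{equation}
are compatible over $\cB$. An \textbf{atom} is a set $C\in\cA$ of positive measure such that, for every $F\in\cF$, the sets $C\cap F$ and $C\setminus F$ are incompatible over $\cB$. Equivalently, each $F\in\cF$ agrees on $C$ with a set in $\cB$.
\end{definition}

\begin{lemma}\label{lem:NFOP}
Let $E\seq V_0\times\dots\times V_k$ be internal and $\ell$-$\NFOP_k$, and let $S=\{0,\dots,k-1\}$. Then the family of sections $E_y\seq V_S$, for $y\in V_k$, is $\ell$-stable over $\cL_S^-$.
\end{lemma}
\begin{proof}
Suppose the sets \eqref{eq:stairs} are compatible, with $F_t=E_{y_t}$. Apply Lemma \ref{lem:count} with $r(f,i_1,\dots,i_{k-1})=f(i_1,\dots,i_{k-1})$. We obtain a configuration in which $(x_\alpha,y_t)\in E$ if and only if $t\leq r(\alpha)$. This is a copy of $\FOP_k(\ell)$.
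\end{proof}

The following is a relative form of the decomposition behind stable regularity in \cite{MP,CT2}.

\begin{proposition}\label{prop:atoms}
If $\cF$ is $\ell$-stable over $\cB$, then $\Omega$ has a countable partition into atoms.
\end{proposition}
\begin{proof}
By exhaustion, it suffices to show that every set $C$ of positive measure contains an atom. Suppose $C$ does not. For each $d$, we construct sets $F_\eta\in\cF$, for $\eta\in 2^{<d}$, such that the $2^d$ leaves
\[
C_\nu=\{x\in C:\text{for all $i<d$, }x\in F_{\nu|i}\Leftrightarrow\nu_i=1\}
\]
are compatible. Suppose this is done for $d$, and let $D$ be the intersection of the supports of the leaves. Treat the leaves in turn. The set $C_\nu\cap D$ has positive measure and is not an atom. So some $F_\nu\in\cF$ cuts it into two compatible pieces. Replace $D$ by the intersection of their supports, which is a subset of $D$ of positive measure, and move to the next leaf. This gives the construction for $d+1$.

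Each $C_\nu$ is covered by minimal nonempty sets of the finite Boolean algebra generated by the $F_\eta$. Shrinking $D$ once more for each $\nu$, we can choose such a minimal set $c_\nu$, following the branch $\nu$, so that the $c_\nu$ are compatible. Regarding the $c_\nu$ as points, we have a full binary tree of height $d$ in a finite set system. If $d$ is large in terms of $\ell$, then by \cite[Lemma 6.7.9]{Hodges} there are points $c_1,\dots,c_\ell$ and sets $F_1,\dots,F_\ell$ in this system with $c_s\seq F_t$ if and only if $t\leq s$. Then $c_s\seq B_s$ for all $s$, contradicting stability.
\end{proof}

\section{Structure and regularity: relations}\label{sec:rel}

\subsection{Domination}
Call a bounded measurable function $\Psi$ on $V_S$ \textbf{quasicontinuous} if, for each $\eta>0$, there are a cylinder intersection $C$ with $\mu(C)>1-\eta$, and a linear combination $\Psi'$ of indicators of cylinder intersections, such that $|\Psi-\Psi'|\leq\eta$ on $C$. These functions form a vector space. The next lemma is a version of the regularity theorem for averages of Chernikov and Towsner \cite{CT3}.

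\begin{lemma}\label{lem:avg}
Let $\cD$ be a down-set on $I$, and let $S\seq I$ with $S\notin\cD$. For $T\in\cD$, let $b_T$ be $\cL_T$-measurable with values in $[0,1]$. Then $\Psi=\E(\prod_Tb_T|\cL_S)$ is quasicontinuous on $V_S$.
\end{lemma}
\begin{proof}
We induct on $|\cD|$. If every $T\in\cD$ is contained in $S$, approximate each $b_T$ uniformly by step functions. Otherwise, choose a maximal $T\in\cD$ with $T\not\seq S$. By Lemma \ref{lem:loeb}$(a)$, replacing $b_T$ by $b=\E(b_T|\cL_T^-)$ does not change $\Psi$.

Given $\eta>0$, choose a linear combination $b'$ of indicators of cylinder intersections in $V_T$ with $\|b-b'\|_1<\eta^2$. Define $\Psi_1$ like $\Psi$, with $b'$ in place of $b$. Then $\Psi_1$ is quasicontinuous by induction, and
\[
|\Psi-\Psi_1|\leq\E\big(|b-b'|\ \big|\ \cL_{T\cap S}\big).
\]
The right side is at most $\eta$ on a set in $\cL_{T\cap S}$ of measure greater than $1-\eta$. That set is a cylinder intersection in $V_S$, since $T\cap S\neq S$. As $\eta$ was arbitrary, $\Psi$ is quasicontinuous.
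\end{proof}

Let $V=V_0\times\dots\times V_k$ be pseudofinite and $E\seq V$ internal. A set is \textbf{homogeneous} if it is contained in $E$ or disjoint from $E$, up to a null set.

\begin{theorem}\label{thm:UPdom}
If $E$ omits some pattern, then $V$ is covered, up to a null set, by countably many homogeneous cylinder intersections.
\end{theorem}
\begin{proof}
Take a countable union of homogeneous cylinder intersections of maximal measure, and suppose its complement $N$ is not null. Any cylinder intersection meeting $N$ in positive measure then meets both $E$ and $V\setminus E$ in positive measure.

Let $R\seq\prod_jI_j$ be any pattern. Put $E_\alpha=E$ for $\alpha\in R$, and $E_\alpha=V\setminus E$ otherwise. We show, by induction on $\Lambda\seq\prod_jI_j$, that the configurations with
\[
x_\alpha\in E_\alpha\ \ (\alpha\in\Lambda),\qquad x_\alpha\in N\ \ (\alpha\notin\Lambda)
\]
have positive measure. For $\Lambda=\prod_jI_j$ this shows that $E$ contains $R$, which is the desired contradiction. For $\Lambda=\emptyset$, use \eqref{eq:jensen}.

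Suppose the statement holds for $\Lambda$, and fix $\beta\notin\Lambda$. Let $\Psi(x_\beta)$ be the conditional probability, given $x_\beta$, of the conditions at all $\alpha\neq\beta$. Then $\int_N\Psi>0$, so there is $\eta>0$ with $\mu(N\cap\{\Psi>2\eta\})>\eta$. By Lemma \ref{lem:avg}, there is a cylinder intersection of measure greater than $1-\eta$ that splits into finitely many cylinder intersections, on each of which $\Psi$ is within $\eta$ of a constant. One of them, say $C$, meets $N\cap\{\Psi>2\eta\}$ in positive measure. Then $\Psi>0$ on $C$, and $\mu(C\cap E_\beta)>0$. So $\int_{E_\beta}\Psi>0$, which is the statement for $\Lambda\cup\{\beta\}$.
\end{proof}

\subsection{Stable relations}
Write $S_j=\{0,\dots,k\}\setminus\{j\}$, and let $\cL_{<k}$ be the join of the $\cL_T$ with $|T|<k$. We identify subsets of $V_{S_j}$ with their preimages in $V$.

\begin{theorem}\label{thm:UPrel}
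Suppose $E$ is $\ell$-$\NFOP_k$ in every ordering of its coordinates. Then there are countable partitions $\cP_j$ of $V_{S_j}$ such that, on each set $C=C_0\cap\dots\cap C_k$ with $C_j\in\cP_j$, the relation $E$ agrees with a set $D_C\in\cL_{<k}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:NFOP} and Proposition \ref{prop:atoms}, we may take $\cP_j$ to be a partition into atoms, over $\cL_{S_j}^-$, for the sections of $E$ in the $j$th coordinate. Fix $C$, and put $\cD_j=\{T:T\not\supseteq S_j\}$. By Lemma \ref{lem:loeb}$(c)$, the sets $C_j\cap E$ and $C_j\setminus E$ are incompatible over $\cL_{\cD_j}$. So $E$ agrees on $C_j$ with some $D_j\in\cL_{\cD_j}$.

Let $\cD^j=\cD_0\cap\dots\cap\cD_j$. We find by induction $D^j\in\cL_{\cD^j}$ agreeing with $E$ on $C$, starting from $D^0=D_0$. Given $D^{j-1}$, put
\[
X=D^{j-1}\cap\bigcap_{i\geq j}C_i\in\cL_{\cD^{j-1}},\qquad Y=\bigcap_{i<j}C_i\setminus D_j\in\cL_{\cD_j}.
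\]
Then $X\cap Y=(E\cap C)\setminus D_j$ is null. By Lemma \ref{lem:loeb}$(b)$, $\int_Y\E(1_X|\cL_{\cD^j})=0$. So the support $D^j$ of $X$ over $\cL_{\cD^j}$ is disjoint from $Y$. Hence
\[
E\cap C=X\cap C\seq D^j\cap C\seq D_j\cap C=E\cap C.
\]
Finally, $\cL_{\cD^k}=\cL_{<k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
If one of the statements fails, choose a counterexample for each $n$ and take their ultraproduct $E\seq V$. It suffices to find the required data for $E$, with measurable classes and error of measure zero. Indeed, we can then make the classes internal, and {\L}o\'{s}'s theorem gives a contradiction.

Part $(a)$. By Theorem \ref{thm:UPdom}, finitely many homogeneous cylinder intersections cover all but a set $Z$ of measure less than $\epsilon$. Take the $k$-ary partition generated by their defining cylinders.

Part $(b)$. Take $\cP_j$ from Theorem \ref{thm:UPrel}. Choose $q$ so that, for each $j$, some $q-1$ classes of $\cP_j$ cover all but a set $J'_j$ of measure less than $\epsilon/2$. These classes and the sets $J'_j$ form the $k$-ary partition. Call a cell \emph{principal} if it does not use any $J'_j$.

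By Theorem \ref{thm:UPdom}, each principal cell $C=\bigcap_jC_j$ is a countable union of homogeneous cylinder intersections $C'=\bigcap_jC'_j$. By Lemma \ref{lem:loeb}$(a)$,
\[
\E(1_{C'}|\cL_{<k})=\prod_j\E(1_{C'_j}|\cL_{S_j}^-).
\]
So, taking supports over $\cL_{<k}$, we have $\supp(C')=\bigcap_j\supp(C'_j)$ with $\supp(C'_j)\in\cL_{S_j}^-$. The same holds for $C$. Since $C'$ lies in $D_C$ or in its complement, so does $\supp(C')$. Thus $C\cap\supp(C')$ is homogeneous. The sets $\supp(C')$ cover $\supp(C)$, and $C$ is null outside $\supp(C)$.

It follows that there is a finite list of sets, each in some $\cL_{S_j}^-$, with the following property. In the partition of $V$ that they generate, the parts $Q$ for which some principal cell $C$ has $Q\cap C$ inhomogeneous have total measure less than $\delta(q)/2$. Call these parts \emph{bad}.

Approximate each listed set by a union of cells of one $(k-1)$-ary partition, with $m\geq q$ classes, using only the coordinates in the relevant $S_j$. Let $J''_j$ be the union of the approximation errors on $V_{S_j}$. We may arrange that $\mu(J''_j)<\min\{\epsilon/2,\delta(q)/(2k+2)\}$. Each part $Q$ then corresponds to a union $Q^*$ of $(k-1)$-ary cells, which agrees with $Q$ outside $\bigcup_jJ''_j$. Put $J_j=J'_j\cup J''_j$. Let $Z$ be the union of the $Q^*$ with $Q$ bad. Let $D$ be the union of the sets $Q^*\cap C$ with $C$ principal and $Q\cap C\seq E$. These data are as required.
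\end{proof}

\begin{proposition}\label{prop:converse}
Let $\cH$ be a class of finite $(k+1)$-ary relations that includes every pattern contained in one of its members. Suppose that, for all $\epsilon$ and $\delta$, conclusion $(a)$ of Theorem \ref{thm:rel} holds on $\cH$ with a uniform $n$. Then the members of $\cH$ omit a common pattern. If the same is true of conclusion $(b)$, then for some $\ell$ they are all $\ell$-$\NFOP_k$ in every ordering.
\end{proposition}
\begin{proof}
Choose $r_\ell\colon[\ell]^j\to[\ell]$ uniformly at random. There are only $2^{O(\ell^{j-1})}$ cylinder intersections in $[\ell]^j$. So, by Hoeffding's inequality, we may arrange that the ultralimit $r$ of $r_\ell/\ell$ is uniform on $[0,1]$ and independent of $\cL^-$.

If $\cH$ omits no pattern, take $j=k+1$. The relations $\{r_\ell\leq\ell/2\}$ belong to $\cH$ and violate $(a)$ with $\epsilon=1/2$ and $\delta=1/5$.

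Now suppose $\FOP_k(\ell)\in\cH$ for all $\ell$, after reordering coordinates if necessary. Take $j=k$. The map $x_0\mapsto r_\ell(x_0,\cdot)$ shows that $\{(x,y):y\leq r_\ell(x)\}\in\cH$. The ultraproduct is $E=\{(x,y):t(y)\leq r(x)\}$, where $t$ is uniform on $[0,1]$. Suppose $(b)$ holds with $\epsilon=1/(5k+5)$ and $\delta(q)=1/(20q)$, and pass to the ultraproduct of the data.

For each class $c$ on $V_{S_k}$, let $\nu_c(T)=\E(1_{c\setminus J_k}1_{r\in T}|\cL_{S_k}^-)$ for Borel $T\seq[0,1]$. The sum of these random measures is at most Lebesgue measure. Condition on $\cL_{\cD_k}$, where $\cD_k=\{T:T\not\supseteq S_k\}$. This determines $t$, membership in $Z,J_0,\dots,J_{k-1}$, and all classes other than $c$. So, outside $Z\cup\bigcup_{j<k}J_j$, the conditional measure of $(E\smd D)\setminus J_k$ is at least
\[
e(t)=\sum_c\min\{\nu_c[0,t),\,\nu_c[t,1]\}.
\]
Let $\eta=1/(8q)$. The set $\{t:e(t)\geq\eta\}$ carries all but $2\eta$ of each $\nu_c$. So its Lebesgue measure is at least $\sum_c\nu_c[0,1]-1/4$. Since $t$ is independent of $\cL_{S_k}^-$, we get $e\geq\eta$ on a set of measure at least $3/4-\epsilon$. Removing $Z\cup\bigcup_{j<k}J_j$ leaves measure at least $1/2$. The error is therefore at least $1/(16q)>\delta(m)$, a contradiction.
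\end{proof}

\section{Structure and regularity: arbitrary groups}\label{sec:group}

Throughout this section, $G$ is a pseudofinite group, $A\seq G$ is internal and $\ell$-$\NFOP_k$, and $\cZ=\cZ_{k-1}$. Let $\cY$ be the $\sigma$-algebra generated by $\cZ$ and the right translates of $A$. By Lemmas \ref{lem:factor} and \ref{lem:NFOP}, these translates form an $\ell$-stable family over $\cZ$. Our goal is the following companion to Theorem \ref{thm:group}.

\begin{theorem}\label{thm:UPgroup}
There are a finite group $K$ and a measurable map $P\colon G\to K$ such that:
\begin{enumerate}[$(i)$]
\item $P$ is uniformly distributed and independent of $\cZ$, and $A\in\cZ\vee\sigma(P)$;
\item for every $h\in G$, the map $x\mapsto P(x)^{-1}P(xh)$ is $\cZ$-measurable.
\end{enumerate}
Moreover, if $k\geq 2$ then $K$ is abelian.
\end{theorem}

\subsection{The finite extension}

\begin{lemma}\label{lem:finite}
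There are $q\geq 1$ and a uniformly distributed map $\lambda\colon G\to[q]$, independent of $\cZ$, such that $\cY=\cZ\vee\sigma(\lambda)$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:atoms} in $(G,\cY,\mu)$ to get a partition into atoms $C_1,C_2,\dots$. On an atom, every set in $\cY$ agrees with a set in $\cZ$. So if $C$ and $C'$ are atoms and $S=\supp(C\cap C')$, then $C\cap S=C\cap C'=C'\cap S$. In particular $\E(1_C|\cZ)=\E(1_{C'}|\cZ)$ on $C\cap C'$. Hence the positive function
\[
w=\sum_i1_{C_i}\E(1_{C_i}|\cZ)
\]
does not depend on the choice of partition. Right translates of atoms are atoms, so $w$ is invariant, and thus constant.

Each $\E(1_{C_i}|\cZ)$ therefore takes only the values $0$ and $w$. These functions sum to $1$. So $w=1/q$ for an integer $q$, and almost every point lies in exactly $q$ of the sets $\supp(C_i)$. For $x\in C_i$, let $\lambda(x)$ be the number of $i'\leq i$ with $x\in\supp(C_{i'})$.
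\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:UPgroup}$(i)$ and $(ii)$]
Let $\mathrm{Sym}(q)$ act on $[q]$ on the right. For each $h$, the map $x\mapsto\lambda(xh)$ is $\cY$-measurable, uniformly distributed, and independent of $\cZ$. So there is a unique $\cZ$-measurable map $s_h\colon G\to\mathrm{Sym}(q)$ with $\lambda(xh)=\lambda(x)s_h(x)$. It can be read off from the conditional probabilities of the events $\{\lambda(x)=a,\ \lambda(xh)=b\}$. By Lemma \ref{lem:factor}, we may take $s_h(x)$ jointly measurable. By uniqueness,
\[
s_{hh'}(x)=s_h(x)s_{h'}(xh)\quad\text{for almost all }(x,h,h').
\]
Fix $x_0$ such that $h\mapsto s_h(x_0)$ is measurable and this identity holds at $x_0$ for almost all $(h,h')$. Put $u(x_0h)=s_h(x_0)$. Then $u(xh)=u(x)s_h(x)$ for almost all $(x,h)$. It follows that $\lambda(x)u(x)^{-1}$ is constant, so $\lambda$ is a function of $u$. The elements $h$ for which $u(x)^{-1}u(xh)$ is $\cZ$-measurable form a subgroup of full measure, and so every $h$ has this property.

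It remains to make the usual reduction to the Mackey group. Let $p(x)$ be the conditional distribution of $u$ given $\cZ$. Then $p(xh)=p(x)u(x)^{-1}u(xh)$. So $p(x)u(x)^{-1}$ is a constant probability measure $\nu$ on $\mathrm{Sym}(q)$. Thus $p=\nu g$ on $\{u=g\}$, and therefore on the support of this set. In other words, for almost every $x$, we have $p(x)=\nu g$ whenever $p(x)$ charges $g$. It follows that $\nu$ charges the identity, and that $\nu\kappa=\nu$ whenever $\nu$ charges $\kappa$. So $\nu$ is uniform on a subgroup $K$.

Now $p(x)$ is uniform on the coset $Ku(x)$, which is therefore a $\cZ$-measurable function of $x$. Let $a(x)$ be its representative in a fixed transversal. Then $P(x)=u(x)a(x)^{-1}$ satisfies $(i)$ and $(ii)$.
\end{proof}

\subsection{Commutativity}
The next argument is in the spirit of the Eckmann--Hilton principle. Related results are the commutativity of higher binding groups in stable theories \cite{GKK}, and Szegedy's decomposition into higher order characters on abelian groups \cite{Sz}.

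\begin{proof}[Proof that $K$ is abelian when $k\geq 2$]
Let $\pi$ be an irreducible unitary representation of $K$, of dimension $d$. We show that $d=1$. Put $W=\pi\circ P$ and $\rho_h(x)=W(x)^*W(xh)$. Each $\rho_h$ is $\cZ$-measurable. By Schur orthogonality,
\begin{equation}\label{eq:schur}
\E(W_{ij}\overline{W_{i'j'}}|\cZ)=\tfrac1d1_{i=i'}1_{j=j'},\qquad\E(W^*CW|\cZ)=\tfrac1d\tr(C)I
\end{equation}
for every constant matrix $C$. Each left translate $W^g(x)=W(gx)$ has these properties too.

Let $H$ be the set of $g\in G$ such that $W^g=\sigma_gW\tau_g$ for some constant unitary matrix $\sigma_g$ and some $\cZ$-measurable unitary $\tau_g$. This is a subgroup of $G$. By \eqref{eq:schur}, $W^*CW$ is $\cZ$-measurable only if $C$ is scalar. So $\sigma_g$ is unique up to a scalar, and its class $\bar\sigma_g$ defines a homomorphism $H\to\mathrm{PU}(d)$.\medskip

\noindent\emph{Claim 1}: $H$ is measurable and $\mu(H)>0$.

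\noindent\emph{Proof}: We first show that $g\in H$ if and only if $M=\E(W^*CW^g|\cZ)$ is nonzero for some constant $C$. If $g\in H$, take $C=\sigma_g^*$. Conversely, suppose $M\neq 0$. We have $M(xh)=\rho_h(x)^*M(x)\rho_h(gx)$. So $WM(W^g)^*$ is invariant under right translations, and equals a nonzero constant $C'$. The $\cZ$-measurable function $M^*M=(W^g)^*C'^*C'W^g$ equals $c^2I$ for some $c>0$, by \eqref{eq:schur} for $W^g$. Thus $M/c$ and $C'/c$ are unitary, and $W^g=(C'/c)^*W(M/c)$. This proves the equivalence, and measurability of $H$ follows from Lemma \ref{lem:factor}.

Next, consider the identity
\[
W(gx_1\cdots x_k)=W(gx_1\cdots x_{k-1})\,\rho_{x_k}(gx_1\cdots x_{k-1}).
\]
By Lemma \ref{lem:loeb}$(c)$, it shows that $W$ is $\cZ_k$-measurable. Let $f=W_{11}$ and $x=(x_1,\dots,x_k)$. Then $f(g\Pi(x))$ has nonzero integral over some cylinder intersection in $G^{k+1}$. The indicator of this set has the form $a(x)b_g(x)$, where each $b_g$ is the indicator of a cylinder intersection in $G^k$. By the Cauchy--Schwarz inequality in $x$,
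\[
\iiint f(g\Pi(x))\,\overline{f(g'\Pi(x))}\,b_g(x)b_{g'}(x)\,dx\,dg\,dg'>0.
\]
So $\E(f^g\overline{f^{g'}}|\cZ)\neq 0$ for a set of pairs $(g,g')$ of positive measure. For each such pair, left translation by $g'^{-1}$ gives $gg'^{-1}\in H$.\claim\medskip

Put $\sigma_g=0$ for $g\notin H$. The next claim is the only place where we use $k\geq 2$.\medskip

\noindent\emph{Claim 2}: The map $g\mapsto\sigma_g$ can be chosen to be $\cZ$-measurable.

\noindent\emph{Proof}: For $g\in H$ and a fixed unitary $\sigma$, we have $\E(W^*\sigma^*W^g|\cZ)=\frac1d\tr(\sigma^*\sigma_g)\tau_g$. So $g\mapsto|\tr(\sigma^*\sigma_g)|$ is measurable. As $\sigma$ ranges over a countable dense set, these functions determine $\bar\sigma_g$. Hence $\bar\sigma$ is measurable, and we lift it by a Borel section $\mathrm{PU}(d)\to\mathrm{U}(d)$.

By Claim 1, $H$ has finite index. Fix a finite right transversal. If $v\in Ht$ with $t$ in the transversal, then $vw\in H$ if and only if $tw\in H$, and in that case $\bar\sigma_{vw}=\bar\sigma_{vt^{-1}}\bar\sigma_{tw}$. So $\sigma_{vw}$ is a Borel function of a measurable function of $v$ and a measurable function of $w$. Take $v=g_1$ and $w=g_2\cdots g_k$. Since $k\geq 2$, each omits one of the variables.\claim\medskip

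Now work on $G^{2k}$, with $g=g_1\cdots g_k$ and $h=h_1\cdots h_k$. Let $\cD_1$ consist of the sets of variables that omit some $h_i$, and $\cD_2$ of those that omit some $g_i$. Let $\cD_0=\cD_1\cap\cD_2$, and write $\E_i$ for conditional expectation over $\cL_{\cD_i}$. Put
\[
T=W(g),\qquad B=\sigma_gW(h),\qquad\rho=T^*W(gh),\qquad\tau=B^*W(gh).
\]
By Lemma \ref{lem:loeb}$(c)$ and Claim 2, $T$ and $\tau$ are $\cL_{\cD_1}$-measurable, while $B$ and $\rho$ are $\cL_{\cD_2}$-measurable. Both $\sigma_g$ and $1_H(g)$ are $\cL_{\cD_0}$-measurable. Also $\tr(B^*T\rho\tau^*)=d\,1_H(g)$. Expanding the trace and using Lemma \ref{lem:loeb}$(b)$, we obtain
\begin{equation}\label{eq:EH}
d\,\mu(H)=\sum_{i,j,a,b}\int\E_0(T_{ia}\overline{\tau_{jb}})\ \E_0(\overline{B_{ij}}\rho_{ab}).
\end{equation}

By \eqref{eq:schur} and Lemmas \ref{lem:loeb}$(c)$ and \ref{lem:factor}, the entries of $\sqrt d\,T$ are conditionally orthonormal with respect to $\E_2$, and hence with respect to $\E_0$. Likewise, on $\{g\in H\}$, the entries of $\sqrt d\,B$ are conditionally orthonormal with respect to $\E_1$, and hence $\E_0$. Bessel's inequality gives
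\begin{align*}
\sum_{i,j,a,b}|\E_0(T_{ia}\overline{\tau_{jb}})|^2&\leq\frac1d\sum_{j,b}\E_0|\tau_{jb}|^2=1_H(g),\\
\sum_{i,j,a,b}|\E_0(\overline{B_{ij}}\rho_{ab})|^2&\leq\frac{1_H(g)}d\sum_{a,b}\E_0|\rho_{ab}|^2=1_H(g).
\end{align*}
By Cauchy--Schwarz, the right side of \eqref{eq:EH} is at most $\mu(H)$. Since $\mu(H)>0$, we conclude that $d=1$.
\end{proof}

\subsection{Finite groups}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Let $(G,A)$ be an ultraproduct of counterexamples. Take $K$ and $P$ from Theorem \ref{thm:UPgroup}, write $K$ additively, and let $q=|K|$. There is a $\cZ$-measurable map $U$, from $G$ to subsets of $K$, such that $A=\{x:P(x)\in U(x)\}$ a.e. We may assume that $P$ and $U$ are internal, and that each value of $U$ is taken with positive measure. For each level set $B$ of $U$, the set $B\cap P^{-1}(a)$ has measure $\mu(B)/q$, and is contained in $A$ or disjoint from it a.e. So $(ii)$ and $(iii)$ hold in $G$ with error zero.

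Any internal $\cZ$-measurable function with finitely many values has order $k-1$, with error $\delta(q)$ and some finite complexity. This applies to $U$ and to every derivative of $P$. The set of $h$ for which complexity $n$ suffices is internal, and these sets increase to $G$. By countable saturation, one $n$ works for all $h$. This gives $(i)$.

For $(iv)$, suppose $U_1,\dots,U_\ell$ are values of $U$, and $a_s\in U_t+c_t$ if and only if $t\leq s$. For each $x$ and $t$, the set of $y$ with $U(xy)=U_t$ and $P(xy)=P(x)-c_t$ has positive measure. By Fubini's theorem, there are $y_1,\dots,y_\ell$ such that
\[
N=\{x:U(xy_t)=U_t\text{ and }P(xy_t)-P(x)=-c_t\text{ for all }t\}
\]
has positive measure. Note that $N\in\cZ$. For almost every $x\in N$ with $P(x)=a_s$, we have $x\in Ay_t^{-1}$ if and only if $t\leq s$. Each set $N\cap P^{-1}(a_s)$ has support $N$. This contradicts $\ell$-stability of the translates of $A$ over $\cZ$.

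All four properties transfer by {\L}o\'{s}'s theorem, contradicting the choice of counterexamples.
\end{proof}

\section{Structure and regularity: abelian groups}\label{sec:abelian}

\subsection{Nilspaces}
A compact nilspace is a compact metrizable space $X$ with closed sets of cubes $\mathrm{C}^N(X)\seq X^{\{0,1\}^N}$, subject to the axioms in \cite{Ca1,Ca2}. The cubes of an abelian group are the maps $\omega\mapsto x+\sum_i\omega_ih_i$, and a morphism is a map preserving cubes. We need the following properties.

\begin{fact}[\cite{Ca1,Ca2}]\label{fact:nil}
Let $X$ be a compact $k$-step nilspace.
\begin{enumerate}[$(a)$]
\item Each vertex of a $(k+1)$-cube is a continuous function of the others.
\item $X$ carries a Haar probability measure of full support, and so does each $\mathrm{C}^N(X)$. For each vertex $\omega$, the latter disintegrates over the value $x=c(\omega)$ into measures $\mu_x$ that depend weakly continuously on $x\in X$.
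\item There is a principal bundle $\pi\colon X\to X'$ over a compact $(k-1)$-step nilspace, whose group $K$ is compact and abelian. This is the \textbf{last structure group}. Adding an element of $K$ at one vertex preserves $\mathrm{C}^k(X)$ and its measure. Two $(k+1)$-cubes with the same image in $X'$ differ by a map $\{0,1\}^{k+1}\to K$ with alternating sum zero.
\item If $K_0\leq K$ is closed, then $X/K_0$ is a compact $k$-step nilspace with last structure group $K/K_0$. Also, $X$ is an inverse limit of $k$-step nilspaces of finite rank, whose last structure groups are quotients of $K$. All these quotient maps preserve the Haar measures on cubes.
\end{enumerate}
\end{fact}

Let $G$ be a pseudofinite abelian group. Call a measurable map $\phi\colon G\to X$ \textbf{equidistributed} if, for every $N$, it sends the Loeb measure on $N$-cubes of $G$ to the Haar measure on $\mathrm{C}^N(X)$. The next fact is the ultraproduct form of the regularity theorem of Candela and Szegedy. Part $(a)$ is the structure theorem of \cite{CS1} as applied in \cite{CS2}, and part $(b)$ comes from the stability theorem for morphisms in \cite{CS2}.

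\begin{fact}[{\cite{CS1}, \cite[Sections 3--5]{CS2}}]\label{fact:CS}
\begin{enumerate}[$(a)$]
\item For any bounded measurable $f$ on $G$, there is an equidistributed map $\phi$ to a compact $k$-step nilspace such that $\|f-\E(f|\phi)\|_{U^{k+1}}=0$.
\item An equidistributed map to a compact nilspace of finite rank agrees a.e. with the ultralimit of a sequence of morphisms from the finite factors of $G$.
\end{enumerate}
\end{fact}

Here $U^{j+1}$ is the Gowers seminorm. By the Gowers--Cauchy--Schwarz inequality, a function with zero $U^{j+1}$ seminorm is orthogonal to $L^2(\cZ_j)$.

\subsection{Generic compact domination}

\begin{theorem}\label{thm:UPab}
Let $G$ be a pseudofinite abelian group, and let $A\seq G$ be internal with $\Gamma_k(A)$ omitting some pattern. Then there are
\begin{enumerate}[\hspace{5pt}$\ast$]
\item an equidistributed map $\phi$ from $G$ to a compact $k$-step nilspace $X$, and
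\item disjoint open sets $O_0,O_1\seq X$ whose union has full measure,
\end{enumerate}
such that $\phi^{-1}(O_1)\setminus A$ and $\phi^{-1}(O_0)\cap A$ are null. Moreover, if $A$ is $\ell$-$\NFOP_k$, then we may assume that the last structure group of $X$ is finite.
\end{theorem}
\begin{proof}
Apply Fact \ref{fact:CS}$(a)$ to $1_A$. By Fact \ref{fact:nil}$(a)$, applied to cubes with a generic base point, $\phi$ is $\cZ_k$-measurable and $\pi\circ\phi$ is $\cZ_{k-1}$-measurable. By Theorem \ref{thm:UPdom}, $A\in\cZ_k$. So $1_A-\E(1_A|\phi)$ lies in $L^2(\cZ_k)$ and is orthogonal to it. Hence $A=\phi^{-1}(A_1)$ a.e., for some Borel set $A_1\seq X$.\medskip

\noindent\emph{Claim}: If $A$ is $\ell$-$\NFOP_k$, then $A_1$ is invariant a.e. under an open subgroup of $K$.

\noindent\emph{Proof}: Let $\cZ$, $\cY$, and $q$ be as in Lemma \ref{lem:finite}. Choose a Borel section $s$ of $\pi$. For a character $\chi$ of $K$, put $u_\chi(x)=\chi(x-s(\pi(x)))$ and $v_\chi=u_\chi\circ\phi$. If $\chi\neq 1$, translating one vertex as in Fact \ref{fact:nil}$(c)$ shows that $\|v_\chi\|_{U^k}=0$. So the $v_\chi$ are conditionally orthonormal over $\cZ$.

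By Fact \ref{fact:nil}$(c)$, the alternating product of $v_\chi$ over a $(k+1)$-cube is a.e. a Borel function of the values of $\pi\circ\phi$ on that cube. Apply this to the cube with base point $x$ and directions $h,h_1,\dots,h_k$. For almost every $(x,h)$, it shows that $v_\chi(y+h)\overline{v_\chi(y)}$, evaluated at $y=x+h_1+\dots+h_k$, is $\cL^-$-measurable in $(h_1,\dots,h_k)$. So $v_\chi(\cdot+h)\overline{v_\chi}$ is $\cZ$-measurable for almost every $h$, and hence for every $h$.

Since $\cY$ is invariant and contains $\cZ$, it follows that $\E(v_\chi|\cY)\overline{v_\chi}$ is invariant, and so constant. Thus $v_\chi$ is either $\cY$-measurable or orthogonal to $L^2(\cY)$. The characters of the first kind form a subgroup $\Lambda$. As $\cY=\cZ\vee\sigma(\lambda)$ and $\lambda$ takes $q$ values, conditional orthonormality gives $|\Lambda|\leq q$.

Finally, expand $1_{A_1}=\sum_\chi(a_\chi\circ\pi)u_\chi$ along the fibres of $\pi$. Then $a_\chi\circ\pi\circ\phi=\E(1_A\overline{v_\chi}|\cZ)$, which vanishes for $\chi\notin\Lambda$ because $A\in\cY$. So $A_1$ is invariant under the annihilator of $\Lambda$.\claim\medskip

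In the $\NFOP_k$ case, we may therefore replace $X$ by a quotient and assume that $K$ is finite. In either case, put $A_0=X\setminus A_1$. Let $O_i$ be the set of points having a neighborhood that is contained in $A_i$ up to a null set. These sets are open and disjoint, and $O_i\setminus A_i$ is null. It remains to show that $\partial=X\setminus(O_0\cup O_1)$ is null.

First we note a continuity property. Fix a vertex $\omega_0\in\{0,1\}^N$, and let $\mu_x$ be as in Fact \ref{fact:nil}$(b)$. For bounded Borel functions $f_\omega$ on $X$, the function
\begin{equation}\label{eq:dual}
\Psi(x)=\int\prod_{\omega\neq\omega_0}f_\omega(c(\omega))\,d\mu_x(c)
\end{equation}
is continuous. This is clear when the $f_\omega$ are continuous. Two distinct vertices of a random cube are independent. So, for $\omega\neq\omega_0$, the law of $c(\omega)$ under $\mu_x$ is Haar measure for almost every $x$, and then for every $x$ by continuity. Hence bounded approximation of the $f_\omega$ in $L^1$ gives uniform approximation of $\Psi$.

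Suppose $\partial$ is not null, and fix a coloring $\kappa\colon\{0,1\}^N\to\{0,1\}$. We show by induction on $T\seq\{0,1\}^N$ that the cubes with $c(\omega)\in A_{\kappa(\omega)}$ for $\omega\in T$, and $c(\omega)\in\partial$ for $\omega\notin T$, have positive measure. For $T=\emptyset$, this follows from \eqref{eq:jensen} and equidistribution. Given $T$ and $\omega_0\notin T$, let $\Psi$ be the function \eqref{eq:dual} defined by the conditions at the other vertices. Then $\int_\partial\Psi>0$. So $\Psi$ is positive on a neighborhood of a point of $\partial$. This neighborhood meets $A_{\kappa(\omega_0)}$ in positive measure, which completes the induction.

Pulling back by $\phi$, we see that $A$ induces every coloring of $\{0,1\}^N$ on some cube of $G$. Given a pattern on $I_0\times\dots\times I_k$, index the directions of the cube by the disjoint union of the $I_j$. The points $x+h_{i_0}+\dots+h_{i_k}$, for $i_j\in I_j$, correspond to distinct vertices, and so can be colored at will. Thus $\Gamma_k(A)$ contains every pattern, a contradiction.
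\end{proof}

\subsection{Finite abelian groups}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $(G,A)$ be an ultraproduct of counterexamples $(G_n,A_n)$, and apply Theorem \ref{thm:UPab}. In an inverse limit, each open set is an increasing union of open sets pulled back from the terms of the system. So, by Fact \ref{fact:nil}$(d)$, we may replace $X$ by a quotient of finite rank, at the cost that $O_0\cup O_1$ now only has measure greater than $1-\epsilon$. In the $\NFOP_k$ case, we ask for measure greater than $1-\epsilon/|K|$, and we continue to write $K$ for the last structure group of the quotient.

Choose a compact set $C\seq O_0\cup O_1$ of measure greater than $1-\epsilon$. In the $\NFOP_k$ case, we can make $C$ invariant under $K$ by intersecting translates. The sets $C\cap O_i$ are compact. Take $m$, at least the complexity of $X$, such that the closed $2/m$-neighborhood $N_i$ of $C\cap O_i$ lies in $O_i$. Let $Z'$ be the set of points at distance at least $1/m$ from $C$. In the $\NFOP_k$ case, replace $Z'$ by $Z'+K$. In both cases $Z'$ is closed and disjoint from $C$.

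By Fact \ref{fact:CS}$(b)$, $\phi$ is the ultralimit of morphisms $\phi_n\colon G_n\to X$. Along the ultrafilter, $Z_n=\phi_n^{-1}(Z')$ has limiting density less than $\epsilon$, while
\[
Y_n=(\phi_n^{-1}(N_1)\setminus A_n)\cup(\phi_n^{-1}(N_0)\cap A_n)
\]
has limiting density zero. Cover $X$ by $M$ open balls of radius $1/(2m)$. The preimage of each ball has positive limiting density, and each $B_g$ contains one of these preimages. So the densities of the sets $B_g$ are bounded below uniformly. If $g\notin Z_n$, then $B_g\seq\phi_n^{-1}(N_i)$ for some $i$. This gives $(ii)$ for almost all $n$.

For $(i)$, choose a maximal set of elements $g\notin Z_n$ whose images are pairwise at distance at least $1/m$. There are at most $M$ of them, and their neighborhoods $B_g$ cover $G_n\setminus Z_n$. Let $D$ be the union of those contained in $\phi_n^{-1}(N_1)$. Then $(A_n\smd D)\setminus Z_n\seq Y_n$. So almost all $(G_n,A_n)$ satisfy the theorem, a contradiction.
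\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:concrete}]
We run the previous proof on a sequence of counterexamples. Note that $X$ is fixed, and that the morphisms $\phi_n$ equidistribute on cubes along the ultrafilter. In the terminology of \cite{CS2}, they become arbitrarily well balanced.

Part $(a)$. By \cite{CGS}, a finite rank $k$-step nilspace receiving arbitrarily well balanced morphisms from groups $\F_p^N$ is finite and $p$-homogeneous. The same paper shows that there are then a finite abelian $p$-group $L$, with a filtration $L=L_1\geq\dots\geq L_{k+1}=0$, and a morphism $L\to X$ through which every morphism $\F_p^N\to X$ lifts. After embedding $L$ in a torus, the lift of $\phi_n$ is a tuple of polynomials of degree at most $k$. These determine $D$. Its reduction modulo $L_k$ is likewise a tuple of polynomials of degree at most $k-1$. These determine $\pi\circ\phi_n$, and hence $Z_n$. The number of polynomials does not depend on $n$, and the density of $Y_n$ tends to zero.

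Part $(b)$. We may take $G_n=\Z/p_n\Z$ with $p_n\to\infty$. By \cite[Section 6]{CS2}, a finite rank nilspace receiving arbitrarily well balanced morphisms from such groups has tori as its structure groups. The last structure group is also finite, and so it is trivial.
\end{proof}

\begin{remark}
The exceptional set in Corollary \ref{cor:concrete}$(a)$ cannot be removed, already for $k=2$; see the discussion of the Green--Sanders example in \cite{TW2,TW4}. In nonabelian groups, the derivatives of the map $P$ in Theorem \ref{thm:group} have lower order only up to the error $\delta(q)$. We have not shown that $P$ can be replaced by an exact algebraic object, as in Theorem \ref{thm:abelian}.
\end{remark}

\end{document}
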